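\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\large\bf Transverse $L^2$ Stability of Line Solitons and Multisolitons for the KP-II Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
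The KdV soliton and all KdV multisolitons are shown to be orbitally stable under the KP-II flow for perturbations in $L^2(\R^2)$. No weight, additional derivative or low-frequency condition is imposed. The basic bound is linear in the perturbation, uniform in time, and valid for perturbations of any size. For small perturbations we also control the slopes and speeds of the crests. The proof combines the mass with perturbation determinants of the heat operator, one for each spectral gap of the multisoliton.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for the Kadomtsev--Petviashvili II equation (KP-II)
\begin{equation}\label{KP}
\left\{\begin{array}{l}
(u_t+u_{xxx}-6uu_x)_x+3u_{yy}=0,\\
u(0,x,y)=Q(0,x)+w_0(x,y),
\end{array}\right.
\end{equation}
where $u$ is real valued and $Q(t,x)$ is a soliton or multisoliton of the KdV equation. The equation models long, weakly two dimensional waves in shallow water. It was introduced in \cite{KP} to decide whether a KdV soliton survives a bending of its crest.

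Two structures of \eqref{KP} will be relevant. The first is complete integrability. If $W_x=u_y$, the equation $u_t+u_{xxx}-6uu_x+3W_y=0$ is equivalent to $[\partial_t-B,L_u]=0$, where
\begin{equation}\label{Lax}
L_u=\partial_y-\partial_x^2+u,\qquad B=-4\partial_x^3+3(u\partial_x+\partial_xu)+3W;
\end{equation}
see \cite{Dr}. The second is the explicit family of multisolitons. Fix $N\geq1$ and $\kappa_1>\dots>\kappa_N>0$. For $\gamma\in\R^N$ put
\begin{equation}\label{tau}
\tau_\gamma(x)=\sum_{S\subset\{1,\dots,N\}}c_S\prod_{j\in S}e^{-2\kappa_j(x-\gamma_j)},\qquad
c_S=\prod_{\substack{i,j\in S\\ i<j}}\Big(\frac{\kappa_i-\kappa_j}{\kappa_i+\kappa_j}\Big)^2,
\end{equation}
and $R_\gamma=-2\partial_x^2\log\tau_\gamma$. Throughout the paper
\[
Q(t,x)=R_{\gamma^0+t\mathbf c}(x),\qquad \mathbf c=(4\kappa_1^2,\dots,4\kappa_N^2),\qquad \gamma^0\in\R^N.
\]
For $N=1$ this is the line soliton $-2\kappa^2\sech^2\kappa(x-\gamma^0-4\kappa^2t)$.

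The transverse stability problem has a long history. The line soliton is spectrally stable for KP-II \cite{APS,Bu} and nonlinearly unstable for KP-I \cite{RT}. Bourgain \cite{Bo} solved KP-II globally in $L^2(\R^2)$. Hadac, Herr and Koch \cite{HHK} treated small data in the critical space, and singled out the nonlinear stability of the line soliton as an outstanding problem. Molinet, Saut and Tzvetkov \cite{MST} constructed global solutions of \eqref{KP} for all $w_0\in L^2$. On the cylinder $\R\times\T$, Mizumachi and Tzvetkov \cite{MT} proved $L^2$ stability of one soliton by means of the Miura map.

On the plane, Mizumachi proved orbital and asymptotic stability of one soliton, first for small exponentially localized perturbations \cite{M15}. He then treated perturbations in $(1+x^2)^{-1/2-0}H^1$ or in $H^1\cap\partial_xL^2$ which are small in norms stronger than that of $L^2$ \cite{M18}. Pompili \cite{Po} used the B\"acklund transform to obtain $L^2$ stability on a manifold of codimension one in a weighted space. For several solitons, there are Mizumachi's linear stability theorem for elastic two-line solitons \cite{M24} and Wu's $L^\infty$ stability theorem for small, smooth and localized perturbations of a class of multi-line solitons \cite{Wu}. To our knowledge, stability for general perturbations in $L^2(\R^2)$, the space of the conserved mass, has remained open even for $N=1$.

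We settle this problem for every $N$. The guiding idea is due to Killip, Visan and Zhang \cite{KVZ}. We know it through the work of Chen, Lu and Wang \cite{CLW} on the fourth-order Schr\"odinger equation, whose scheme formally resembles ours: evaluate the perturbation determinant of the Lax operator at a family of spectral parameters, and form a weighted sum that controls the desired norm. Here the determinant is taken relative to the multisoliton, with one parameter in each spectral gap of $-\partial_x^2+Q$.

Let $\chi_1,\dots,\chi_N$ solve both equations of the Lax pair for $y\geq-Y$, and let them equal the normalized bound states of $-\partial_x^2+Q(0)$ at $(t,y)=(0,-Y)$. Define
\begin{equation}\label{alpha}
\alpha_n(t)=\frac12\log\frac{g_n(t,Y)}{g_n(t,-Y)}-2Y\sum_{j\leq n}\kappa_j^2,\qquad
g_n=\det\Big(\int\chi_i\chi_j\,dx\Big)_{i,j\leq n}.
\end{equation}
Put $\kappa_{N+1}=0$. As $Y\to\infty$, $\alpha_n$ formally represents a regularization of
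\[
\log\det\big[(L_Q-\mu)^{-1}(L_u-\mu)\big],\qquad -\kappa_n^2<\mu<-\kappa_{n+1}^2.
\]
This interpretation is only a motivation, and the proofs use \eqref{alpha} alone. The functional
\begin{equation}\label{F}
\F(t)=\int_{-Y}^Y\!\int_\R(u^2-Q^2)\,dx\,dy-8\sum_{n=1}^N(\kappa_n-\kappa_{n+1})\alpha_n(t)
\end{equation}
is conserved up to boundary terms. Since $u(t)-Q(t)$ need not stay small, we cannot expand it in a power series. Instead, we bound $\F(0)$ from above by Jensen's inequality, and $\F(t)$ from below by a quantitative Lieb--Thirring inequality on each line $y=\text{const}$.

In the following results, $u$ is the solution given by Proposition \ref{WP}. The constants depend only on $\kappa_1,\dots,\kappa_N$ unless otherwise indicated.

\begin{thm}\label{thm1}
For every real $w_0\in L^2(\R^2)$ and every $t\in\R$,
\begin{equation}\label{main}
\int_\R\ \inf_{\gamma\in\R^N}\|u(t)-R_\gamma\|_{L^2(\R\times[y-1,y+1])}^2\,dy\leq C\|w_0\|_{L^2(\R^2)}^2 .
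\end{equation}
Moreover, let $-\beta_j(t,y)^2$, with $\beta_j\geq0$, be the $j$-th min-max value of the operator $-\partial_x^2+u(t,\cdot,y)$. Then
\begin{equation}\label{amp}
\frac83\sum_{j=1}^N\kappa_j\int_\R|\beta_j(t,y)-\kappa_j|^2\,dy\leq\|w_0\|_{L^2(\R^2)}^2 .
\end{equation}
\end{thm}

\begin{thm}\label{thm2}
There is $\eps_0>0$ with the following property. If $w_0$ is real and $\eps=\|w_0\|_{L^2(\R^2)}\leq\eps_0$, then there is $\Gamma\in C^1(\R^2;\R^N)$ such that, for all $t\in\R$,
\begin{gather}
\|u(t,x,y)-R_{\Gamma(t,y)}(x)\|_{L^2_{x,y}}+\|\partial_y\Gamma(t)\|_{L^2_y}+\|\partial_t\Gamma(t)-\mathbf c\|_{L^2_y}\leq C\eps,\label{mod1}\\
\sup_{y\in\R}|\Gamma(t,y)-\gamma^0-t\mathbf c|\leq C\eps(1+|t|)^{1/2}.\label{mod2}
\end{gather}
\end{thm}

The same argument applies on the cylinder, where $\T_L=\R/L\mathbb Z$.

\begin{thm}\label{thm3}
For every $L>0$ and every real $w_0\in L^2(\R\times\T_L)$,
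\[
\sup_{t\in\R}\ \inf_{\gamma\in\R^N}\|u(t)-R_\gamma\|_{L^2(\R\times\T_L)}\leq C_L\|w_0\|_{L^2(\R\times\T_L)} .
\]
\end{thm}

\begin{rem}
On the plane the phases must be allowed to depend on $y$, because local phase shifts spread along the crest \cite{M15}. The estimates do not require the solitons to be separated, so they hold through all collisions. By the symmetry $u\mapsto u(t,x-by-3b^2t,y+6bt)$, the results on the plane also cover parallel solitons of any inclination.
\end{rem}

\begin{rem}
Theorem \ref{thm3} extends the orbital stability theorem of \cite{MT} to multisolitons and to large perturbations. For KdV itself, stability of multisolitons was proved in \cite{AMV,KV,MS}; the proof in \cite{KV} uses the perturbation determinant. We do not prove asymptotic stability, and we do not treat solitons with non-parallel crests.
\end{rem}

Taking $N=1$ in Theorem \ref{thm2} gives the following statement.

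\begin{cor}
If $\|w_0\|_{L^2(\R^2)}$ is sufficiently small, the line soliton of parameter $\kappa$ satisfies, for some $\Gamma(t,y)$ and all $t\in\R$,
\[
\big\|u(t)+2\kappa^2\sech^2\kappa(x-\Gamma(t,y))\big\|_{L^2(\R^2)}+\|\partial_y\Gamma(t)\|_{L^2(\R)}\leq C\|w_0\|_{L^2(\R^2)}.
\]
\end{cor}

{\bf Notations.} All functions are real valued. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on the $\kappa_j$, and $A\sim B$ if $A\lesssim B\lesssim A$. In particular, constants never depend on $\gamma$. The symbols $\ip\cdot\cdot$ and $\|\cdot\|$ denote the inner product and norm of $L^2(\R_x)$. We set $H_f=-\partial_x^2+f$ and $a_n=\kappa_n-\kappa_{n+1}>0$, so that
\begin{equation}\label{abel}
\sum_{n=1}^Na_n\sum_{j\leq n}b_j=\sum_{j=1}^N\kappa_jb_j .
\end{equation}

\section{Preliminaries}

\subsection{Function spaces and functionals}

Let $\X$ denote $\R^2$ or $\R\times\T_L$, and let $H^\infty=\bigcap_sH^s$. The space $\partial_xH^\infty(\X)$ is dense in $L^2(\X)$.

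For $f\in L^2(\R)$, the essential spectrum of $H_f$ is $[0,\infty)$. We write its min-max values as $-\beta_j(f)^2$, with $\beta_1\geq\beta_2\geq\dots\geq0$. They depend continuously on $f\in L^2$.

\begin{defn}
A \emph{frame} is an $L^2$-orthonormal family $\psi=(\psi_1,\dots,\psi_N)$ in $H^1(\R)$. We denote by $P_n$ the orthogonal projection onto the span of $\psi_1,\dots,\psi_n$, and put
\begin{align*}
e(f,\psi)&=\|f\|^2+8\sum_{j=1}^N\kappa_j\ip{\psi_j}{H_f\psi_j}+\frac83\sum_{j=1}^N\kappa_j^3,\\
\G(f)&=\|f\|^2-8\sum_{j=1}^N\kappa_j\beta_j(f)^2+\frac83\sum_{j=1}^N\kappa_j^3 .
\end{align*}
\end{defn}

The min-max principle gives Ky Fan's inequality $\sum_{j\leq n}\ip{\psi_j}{H_f\psi_j}\geq-\sum_{j\leq n}\beta_j^2$. Hence, by \eqref{abel},
\begin{equation}\label{KyFan}
e(f,\psi)\geq\G(f).
\end{equation}

\begin{defn}
Let $\theta(x)=\frac12\big|[-1,1]\cap(-\infty,x]\big|$ and $\theta_a=\theta(\cdot-a)$. For $g\in L^1(\R)$ put
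\[
\sn g=\sup_{a\in\R}\Big|\int\theta_ag\,dx\Big|\leq\|g\|_{L^1}.
\]
\end{defn}

\subsection{Known results}

The first two propositions are classical; see \cite{DT,GGKM,KayM}.

\begin{prop}[Multisolitons]\label{sol}
The function $R_{\gamma+t\mathbf c}$ solves KdV. The spectrum of $H_{R_\gamma}$ consists of $[0,\infty)$ and the simple eigenvalues $-\kappa_j^2$. The normalized eigenfunctions $\phi_j=\phi_j^\gamma$ satisfy
\begin{equation}\label{ident}
\partial_{\gamma_j}\log\tau_\gamma=2\kappa_j\int_x^\infty\phi_j^2,\qquad
R_\gamma=-4\sum_j\kappa_j\phi_j^2,\qquad
\|R_\gamma\|^2=\frac{16}3\sum_j\kappa_j^3 .
\end{equation}
For $k>\kappa_1$, let $\tau^\pm_\gamma$ be obtained from \eqref{tau} by multiplying the term of index $S$ by $\prod_{j\in S}\big(\frac{k+\kappa_j}{k-\kappa_j}\big)^{\pm1}$. Then $h_\pm=e^{\pm kx}\tau_\gamma^\pm/\tau_\gamma$ solve $(H_{R_\gamma}+k^2)h=0$.
\end{prop}

\begin{prop}[Commutation]\label{comm}
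Let $f$ be a Schwartz function with $\beta=\beta_1(f)>0$. Let $\phi>0$ be the ground state of $H_f$ and $V=-\phi'/\phi$. Then $V'$ is Schwartz, $V(\pm\infty)=\pm\beta$, and $f=V^2-V'-\beta^2$. The potential $\tilde f=f+2V'$ satisfies $\beta_j(\tilde f)=\beta_{j+1}(f)$ for all $j$.
\end{prop}

Let $S(t)$ be the Fourier multiplier with symbol $e^{it(\xi^3-3\eta^2/\xi)}$.

\begin{prop}[{\cite[Theorems 1.1 and 1.2]{MST}}]\label{WP}
Let $s\geq0$ and $w_0\in H^s(\X)$. Then \eqref{KP} has a global solution $u=Q+w$ with $w\in C(\R;H^s(\X))$ and
\begin{equation}\label{Duh}
w(t)=S(t)w_0+\int_0^tS(t-t')\,\partial_x(6Qw+3w^2)(t')\,dt'.
\end{equation}
It is unique in a Bourgain-type subspace and does not depend on $s$. For each $T$, the map $w_0\mapsto w$ is continuous from $L^2(\X)$ to $C([-T,T];L^2(\X))$.
\end{prop}

The normalization in \cite{MST} differs from ours by a rescaling. Theorem 1.2 there is written in the notation of travelling waves, and its authors include the KdV $N$-solitons among the backgrounds it covers.

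\section{Basic Estimates}

\begin{lem}[Uniform bounds]\label{unif}
The functions $R_\gamma$ and $(\phi_j^\gamma)^2$, and each of their derivatives in $(x,\gamma)$, are bounded in $L^1\cap L^\infty(\R_x)$ uniformly in $\gamma$. Moreover,
\begin{equation}\label{chain}
\|R_\gamma-R_{\gamma'}\|\lesssim\min(1,|\gamma-\gamma'|)\lesssim\sum_j\sn{(\phi_j^\gamma)^2-(\phi_j^{\gamma'})^2}.
\end{equation}
\end{lem}

\begin{proof}
Fix $x$ and $\gamma$. Give each set $S$ a probability proportional to its term in \eqref{tau}, and let $n_j$ be the indicator of $\{j\in S\}$. Since $c_S\sim1$, this probability measure is comparable to the product measure obtained by replacing every $c_S$ by $1$. A variance is half the mean square difference of two independent copies, so comparable measures have comparable variances. Thus
\begin{equation}\label{var}
\Var\Big(\sum_jd_jn_j\Big)\sim\sum_jd_j^2\sech^2\kappa_j(x-\gamma_j),\qquad d\in\R^N .
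\end{equation}
The derivatives of $\log\tau_\gamma$ of order at least two are linear combinations of joint cumulants of the $n_j$ of the same order. These are polynomials without constant term in the centered moments of order at least two. Each such moment is at most $\max_j\Var n_j$ in absolute value. Hence all these derivatives are $O(\sum_j\sech^2\kappa_j(x-\gamma_j))$. By \eqref{ident}, this proves the uniform bounds and the first inequality in \eqref{chain}.

For the second, let $d=\gamma'-\gamma$ and choose $j$ with $|d_j|$ maximal. The Hessian of $\log\tau_\gamma$ in $\gamma$, evaluated on $d$, is $\Var(2\sum_i\kappa_id_in_i)$. For $|x-\gamma_j|\leq1$, \eqref{var} therefore gives
\begin{align*}
d\cdot\big(\nabla_\gamma\log\tau_{\gamma'}-\nabla_\gamma\log\tau_\gamma\big)(x)
&\gtrsim d_j^2\int_0^1\sech^2\kappa_j(x-\gamma_j-sd_j)\,ds\\
&\gtrsim|d|\min(1,|d|).
\end{align*}
By \eqref{ident}, the average of the left side over these $x$ is
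\[
\sum_i2\kappa_id_i\int\theta_{\gamma_j}\big((\phi_i^{\gamma'})^2-(\phi_i^\gamma)^2\big)\,dx .
\]
Dividing by $|d|$ proves the claim.
\end{proof}

The eigenvalue equation now also gives $\|\phi_j^\gamma\|_{H^1}\lesssim1$. The next lemma combines the positivity found by Karlin and McGregor \cite{KM} with Feynman's use of Jensen's inequality \cite{Fey}.

\begin{lem}[Lower bound for the determinants]\label{Jensen}
Let $w\in C([y_0,y_1];L^\infty(\R))$ and $R=R_\gamma$. Let $\chi_j$ solve $\partial_y\chi_j=-H_{R+w}\chi_j$ with $\chi_j(y_0)=\phi_j$. Then, for $1\leq n\leq N$,
\[
\det\big(\ip{\chi_i(y_1)}{\chi_j(y_1)}\big)_{i,j\leq n}^{1/2}\geq\exp\int_{y_0}^{y_1}\sum_{j\leq n}\Big(\kappa_j^2-\int w\phi_j^2\,dx\Big)dy .
\]
\end{lem}

\begin{proof}
Let $\Omega=\{x_1<\dots<x_n\}\subset\R^n$. On $\Omega$ put
\[
\Phi=\det(\phi_i(x_l))_{i,l\leq n},\qquad X=\det(\chi_i(x_l,y))_{i,l\leq n}.
\]
Then $\|\Phi\|_{L^2(\Omega)}=1$, and the left side of the claimed inequality is $\|X(y_1)\|_{L^2(\Omega)}$.

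Restriction to $\Omega$ identifies the operator $\sum_l(-\partial_{x_l}^2+R(x_l))$ on antisymmetric functions with the corresponding Dirichlet operator $\mathbf H$ on $\Omega$. Its semigroup preserves positivity. Its lowest eigenvalue $E=-\sum_{j\leq n}\kappa_j^2$ is simple, with eigenfunction $\Phi$. Thus $\Phi$ has one sign on $\Omega$, and we may assume $\Phi\geq0$.

With $\mathbf w(y)=\sum_lw(x_l,y)$ we have $\partial_yX=-(\mathbf H+\mathbf w)X$ and $X(y_0)=\Phi$. Approximate $\mathbf w$ uniformly by step functions of $y$, and apply the Trotter product formula. It follows that $e^{E(y_1-y_0)}(\Phi,X(y_1))_{L^2(\Omega)}$ is a limit of expressions
\[
\Big(\Phi,\ \prod_{k=1}^Ke^{-h\mathbf w_k}e^{-h(\mathbf H-E)}\Phi\Big)_{L^2(\Omega)},\qquad h=\frac{y_1-y_0}K,
\]
where the $\mathbf w_k$ are values of the step functions. Since $e^{-h(\mathbf H-E)}\Phi=\Phi$, each expression is the integral of $\exp(-h\sum_k\mathbf w_k(\mathbf x_k))$ against a probability measure on $\Omega^K$ whose marginals all have density $\Phi^2$. By Jensen's inequality it is at least $\exp(-h\sum_k\int_\Omega\mathbf w_k\Phi^2)$.

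Finally, $\int_\Omega\mathbf w\Phi^2=\sum_{j\leq n}\int w\phi_j^2$ and $\|X\|_{L^2(\Omega)}\geq(\Phi,X)_{L^2(\Omega)}$. Passing to the limit proves the lemma.
\end{proof}

\section{Local coercivity}

Time plays no role in this section.

\subsection{Estimates on a line}

The inequality $\G\geq0$ follows from the trace formula of Zakharov and Faddeev \cite{ZF}. We use the commutation proof of Benguria and Loss \cite{BL} and keep track of the remainder. A related stability estimate for one eigenvalue is due to Carlen, Frank and Lieb \cite{CFL}.

\begin{lem}\label{static}
For every $f\in L^2(\R)$, with $\beta_j=\beta_j(f)$,
\[
\G(f)\geq\frac83\sum_{j=1}^N(\beta_j-\kappa_j)^2(2\beta_j+\kappa_j),\qquad
\inf_\gamma\|f-R_\gamma\|^2\lesssim\G(f).
\]
\end{lem}

\begin{proof}
By continuity, we may assume that $f$ is Schwartz. We prove by induction on $N$ that the first inequality holds and that $\|f-R_\gamma\|^2\lesssim\G(f)$ for some $\gamma$. For $N=0$ we interpret $\G(f)=\|f\|^2$ and $R_\gamma=0$. If $\beta_1=0$, then $\G(f)=\|f\|^2+\frac83\sum\kappa_j^3$ and both claims are clear. So let $\beta=\beta_1>0$, and write $k=\kappa_1$.

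{\bf Step 1. Removing one eigenvalue.} Take $V$ and $\tilde f=V^2+V'-\beta^2$ from Proposition \ref{comm}. Then
\[
\|f\|^2-\|\tilde f\|^2=-4\int V'(V^2-\beta^2)\,dx=\frac{16}3\beta^3 .
\]
If $\tilde\G$ is the functional associated with $(\kappa_2,\dots,\kappa_N)$, it follows that
\begin{equation}\label{rec}
\G(f)=\tilde\G(\tilde f)+\frac83(\beta-k)^2(2\beta+k).
\end{equation}
This proves the first inequality.

Put $\delta^2=\G(f)$. By \eqref{rec} and the induction hypothesis, there is a multisoliton $\tilde R$ with parameters $(\kappa_2,\dots,\kappa_N)$ such that
\[
\|\tilde f-\tilde R\|+|\beta-k|\lesssim\delta .
\]
Also $\|f\|^2=\|\tilde f\|^2+\frac{16}3\beta^3\lesssim1+\delta^2$. This settles the second claim when $\delta$ exceeds any fixed positive constant. From now on $\delta$ is small.

{\bf Step 2. Adding the soliton back.} Let $h_\pm=e^{\pm kx}m_\pm$ be the solutions of $(H_{\tilde R}+k^2)h=0$ from Proposition \ref{sol}. Their formula shows that $m_\pm\sim1$ and $|m_\pm'|\lesssim1$, and that $m_\pm'\to0$ at infinity. Hence $h_+'/h_++h_-'/h_-$ tends to zero at both ends of $\R$. Since $V(\pm\infty)=\pm\beta$, there is a point $a$ with
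\[
2V(a)=(h_+'/h_++h_-'/h_-)(a).
\]
Set
\[
h=\frac{h_+}{h_+(a)}+\frac{h_-}{h_-(a)},\qquad V_0=\frac{h'}h,\qquad R=\tilde R-2V_0'.
\]
Multiplying $h$ by the function \eqref{tau} of $\tilde R$ gives a constant multiple of $e^{kx}\tau_\gamma$ for some $\gamma\in\R^N$. Thus $R=R_\gamma$. Furthermore,
\begin{gather*}
V_0(a)=V(a),\qquad V_0'+V_0^2=\tilde R+k^2,\\
h(x)\sim e^{k|x-a|},\qquad\|V_0\|_{L^\infty}+\|V_0'\|\lesssim1 .
\end{gather*}

{\bf Step 3. Comparison.} Put $\lambda=\beta/k=1+O(\delta)$ and $z=V-\lambda V_0$. Then $z\in L^2$, $|z(a)|\lesssim\delta$, and
\begin{equation}\label{zeq}
z'+2\lambda V_0z+z^2=p:=\tilde f-\lambda^2\tilde R+(\lambda^2-\lambda)V_0',\qquad\|p\|\lesssim\delta .
\end{equation}
Integrating from $a$ gives
\[
z(x)=\Big(\frac{h(a)}{h(x)}\Big)^{2\lambda}z(a)+\int_a^x\Big(\frac{h(x')}{h(x)}\Big)^{2\lambda}(p-z^2)(x')\,dx' .
\]
For $x'$ between $a$ and $x$, the kernel is $O(e^{-k|x-x'|})$. Hence $M(x)=\sup_{[a,x]}|z|$ satisfies $M\lesssim\delta+M^2$, and continuity yields $\|z\|_{L^\infty}\lesssim\delta$. Young's inequality then gives $\|z\|\lesssim\delta+\delta\|z\|$, so $\|z\|\lesssim\delta$. By \eqref{zeq}, $\|z'\|\lesssim\delta$ as well. We conclude that
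\[
\|f-R\|=\|\tilde f-\tilde R-2z'-2(\lambda-1)V_0'\|\lesssim\delta.\qedhere
\]
\end{proof}

\begin{lem}\label{frame}
Let $f\in L^2(\R)$, let $\psi$ be a frame, and let $\gamma\in\R^N$. Choose the signs of $\phi_j=\phi_j^\gamma$ so that $\ip{\psi_j}{\phi_j}\geq0$. Then
\[
\sum_j\|\psi_j-\phi_j\|_{H^1}^2\lesssim e(f,\psi)+\|f-R_\gamma\|^2 .
\]
\end{lem}

\begin{proof}
Write $H=H_{R_\gamma}$ and $g=f-R_\gamma$, and denote the left side by $d^2$. By \eqref{ident},
\begin{equation}\label{expand}
e(f,\psi)=\|g\|^2+8\sum_j\kappa_j\int g(\psi_j^2-\phi_j^2)\,dx+8Z,
\end{equation}
where $Z=\sum_j\kappa_j\ip{\psi_j}{(H+\kappa_j^2)\psi_j}$.

Let $\Pi_n$ be the projection onto the span of $\phi_1,\dots,\phi_n$. Put $D_n=P_n-\Pi_n$, $D_0=0$ and $\mu_n=-(\kappa_n^2+\kappa_{n+1}^2)/2$. We have $\tr D_n=0$ and
\[
H-\mu_n=|H-\mu_n|(\Pi_n^\perp-\Pi_n),\quad
\Pi_n^\perp D_n\Pi_n^\perp=\Pi_n^\perp D_n^2\Pi_n^\perp,\quad
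\Pi_nD_n\Pi_n=-\Pi_nD_n^2\Pi_n .
\]
Together with \eqref{abel}, these identities give
\[
Z=\sum_na_n\tr\big(D_n(H-\mu_n)\big)=\sum_na_n\big\||H-\mu_n|^{1/2}D_n\big\|_{\mathrm{HS}}^2 .
\]
The spectral gap gives $|H-\mu_n|\gtrsim1$, while $|H-\mu_n|\geq H-\mu_n\geq-\partial_x^2-C$. Therefore $|H-\mu_n|\gtrsim1-\partial_x^2$, and $\|D_n\|_{L^2\to H^1}^2\lesssim Z$.

With $b_j=\ip{\psi_j}{\phi_j}\in[0,1]$, we have
\[
(D_j-D_{j-1})\psi_j=\psi_j-b_j\phi_j,\qquad 1-b_j\leq(1-b_j^2)^{1/2}=\|\psi_j-b_j\phi_j\|.
\]
Thus $d^2\lesssim Z$. Since $\|\psi_j^2-\phi_j^2\|\leq2\|\psi_j-\phi_j\|_{L^\infty}\lesssim d$, identity \eqref{expand} yields $d^2\lesssim e(f,\psi)+\|g\|d$. The claim follows.
\end{proof}

\begin{cor}\label{coer}
For all $\gamma,\gamma'\in\R^N$,
\begin{equation}\label{bilip}
\|R_\gamma-R_{\gamma'}\|\sim\min(1,|\gamma-\gamma'|).
\end{equation}
For every $f\in L^2(\R)$ and every frame $\psi$, there are $\gamma$ and a choice of signs such that
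\begin{equation}\label{close}
\|f-R_\gamma\|^2+\sum_j\|\psi_j-\phi_j^\gamma\|_{H^1}^2\lesssim e(f,\psi).
\end{equation}
\end{cor}

\begin{proof}
Apply Lemma \ref{frame} with $f=R_{\gamma'}$ and $\psi=\phi^{\gamma'}$, for which $e=0$. Combining the result with \eqref{chain} gives \eqref{bilip}. In particular, the set of all $R_\gamma$ is closed in $L^2$. So for any $f$, some $R_\gamma$ lies within twice the distance from $f$ to this set. Now \eqref{close} follows from \eqref{KyFan} and Lemmas \ref{static} and \ref{frame}.
\end{proof}

\subsection{Estimates on a strip}

Corollary \ref{coer} gives no relation between different lines. That relation is supplied by the heat equation.

\begin{prop}\label{strip}
Let $I$ be a compact interval and $u\in C(I;H^\infty(\R))$. Suppose that $\chi_1,\dots,\chi_N\in C^1(I;H^\infty(\R))$ solve $\partial_y\chi=-H_u\chi$ and are linearly independent at each $y\in I$. Let $\psi(y)$ be their Gram--Schmidt frame, and put $e(y)=e(u(y),\psi(y))$. Then
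\[
\inf_\gamma\|u-R_\gamma\|_{L^2(\R\times I)}^2\leq C_{|I|}\int_Ie(y)\,dy .
\]
\end{prop}

\begin{proof}
Constants may depend on $|I|$. For each $y$ choose $\gamma(y)$ as in \eqref{close}; no regularity of this choice is needed.

The projections satisfy $\partial_yP_n=-(1-P_n)H_uP_n-P_nH_u(1-P_n)$. Since $(1-P_n)\psi_j=0$ for $j\leq n$, we obtain
\[
\partial_y\sum_{j\leq n}\int\theta_a\psi_j^2\,dx=-2\sum_{j\leq n}\ip{(1-P_n)\theta_a\psi_j}{(H_u+\kappa_j^2)\psi_j}.
\]
By \eqref{close}, the first factor is $O(1+\sqrt e)$ in $H^1$. With $R=R_{\gamma(y)}$, the second factor is
\[
(H_R+\kappa_j^2)(\psi_j-\phi_j)+(u-R)\psi_j .
\]
This is $O(\sqrt e)$ in $H^{-1}$, because $L^1(\R)\subset H^{-1}(\R)$. Set $e_I=\int_Ie$. Integrating in $y$ and subtracting consecutive values of $n$, we get
\[
\sn{\psi_j(y)^2-\psi_j(y_0)^2}\lesssim\sqrt{e_I}+e_I,\qquad y,y_0\in I .
\]

Choose $y_0$ with $e(y_0)\leq e_I/|I|$. By \eqref{close}, $\|\psi_j(y)^2-(\phi_j^{\gamma(y)})^2\|_{L^1}\lesssim\sqrt{e(y)}$. Hence \eqref{chain} gives
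\[
\|R_{\gamma(y)}-R_{\gamma(y_0)}\|\lesssim\min\big(1,\sqrt{e(y)}+\sqrt{e_I}+e_I\big)\lesssim\sqrt{e(y)}+\sqrt{e_I}.
\]
Therefore $\|u(y)-R_{\gamma(y_0)}\|^2\lesssim e(y)+e_I$, and we integrate over $I$.
\end{proof}

\section{Global stability}

\subsection{Conservation laws}

In this subsection $w_0=\partial_x\omega_0$ with $\omega_0\in H^\infty(\X)$. Functions on the cylinder are regarded as periodic functions on $\R^2$. By Proposition \ref{WP}, $w\in C(\R;H^\infty(\X))$. Define
\[
\omega(t)=S(t)\omega_0+\int_0^tS(t-t')(6Qw+3w^2)(t')\,dt',\qquad W=\omega_y .
\]
Then $\omega,W\in C(\R;H^\infty(\X))$, and $w=\omega_x$ by \eqref{Duh}. Consequently
\begin{equation}\label{strong}
W_x=u_y,\qquad u_t+u_{xxx}-6uu_x+3W_y=0,
\end{equation}
and $w\in C^1(\R;H^\infty(\X))$.

Fix $Y>0$. We construct the functions $\chi_j$ in \eqref{alpha}. On the line $y=-Y$, solve
\[
\partial_t\chi_j=B\chi_j,\qquad\chi_j(0,\cdot,-Y)=\phi_j^{\gamma^0}.
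\]
This is a linear Airy equation with smooth bounded coefficients in its terms of order zero and one. The usual energy estimates solve it in $H^\infty(\R)$ for all $t\in\R$. For each $t$, extend $\chi_j$ to $y\geq-Y$ by solving $L_u\chi_j=0$. By \eqref{Lax} and \eqref{strong}, $(\partial_t-B)\chi_j$ solves the same heat equation and vanishes at $y=-Y$. It therefore vanishes identically, so
\begin{equation}\label{joint}
\partial_y\chi_j=-H_u\chi_j,\qquad\partial_t\chi_j=B\chi_j\qquad(t\in\R,\ y\geq-Y).
\end{equation}

\begin{prop}[Conservation of the determinants]\label{cons}
The determinants $g_n(t,y)$ are positive. If $\psi(t,y)$ is the Gram--Schmidt frame of the $\chi_j$, then
\begin{gather}
\alpha_n(t)=-\int_{-Y}^Y\sum_{j\leq n}\ip{\psi_j}{(H_u+\kappa_j^2)\psi_j}\,dy,\label{al1}\\
|\alpha_n'(t)|\leq3n\sum_\pm\|W(t,\cdot,\pm Y)\|_{L^\infty}.\label{al2}
\end{gather}
\end{prop}

\begin{proof}
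The operator $B-3W$ is skew-symmetric. Thus \eqref{joint} gives
\[
\partial_t\ip{\chi_i}{\chi_j}=6\ip{\chi_i}{W\chi_j},\qquad\partial_y\ip{\chi_i}{\chi_j}=-2\ip{\chi_i}{H_u\chi_j}.
\]
Wherever $g_n>0$, it follows that
\[
\partial_t\log g_n=6\sum_{j\leq n}\ip{\psi_j}{W\psi_j},\qquad\partial_y\log g_n=-2\sum_{j\leq n}\ip{\psi_j}{H_u\psi_j}.
\]
Lemma \ref{Jensen} shows that $g_n(0,y)>0$ for all $y\geq-Y$. The first derivative above is bounded by $6n\|W\|_{L^\infty_x}$, so positivity persists for all $t$. The two formulas now give \eqref{al2} and \eqref{al1}, respectively.
\end{proof}

\begin{prop}\label{key}
Put $e(t,y)=e(u(t,\cdot,y),\psi(t,y))$. For every $t\in\R$,
\begin{equation}\label{keyest}
\int_{-Y}^Ye(t,y)\,dy\leq\int_{-Y}^Y\!\int_\R w_0^2\,dx\,dy+\mathcal B(t,Y).
\end{equation}
For fixed $t$, the error $\mathcal B(t,Y)$ tends to zero as $Y\to\infty$ if $\X=\R^2$, and it is bounded in $Y$ if $\X=\R\times\T_L$.
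\end{prop}

\begin{proof}
By \eqref{al1}, \eqref{abel} and $\|Q\|^2=\frac{16}3\sum\kappa_j^3$, the left side of \eqref{keyest} equals the functional $\F(t)$ in \eqref{F}.

At $t=0$ we have $g_n(0,-Y)=1$. Lemma \ref{Jensen} therefore gives
\[
\alpha_n(0)\geq-\sum_{j\leq n}\int_{-Y}^Y\!\int_\R w_0\phi_j^2\,dx\,dy .
\]
Since $a_n>0$, we obtain from \eqref{abel} and \eqref{ident} that
\[
\F(0)\leq\int_{-Y}^Y\!\int_\R\Big(w_0^2+2w_0\Big(Q(0)+4\sum_j\kappa_j\phi_j^2\Big)\Big)dx\,dy=\int_{-Y}^Y\!\int_\R w_0^2\,dx\,dy .
\]

Next, \eqref{strong} and $\int u_yW\,dx=\int W_xW\,dx=0$ give
\[
\partial_t\int u^2\,dx=-6\partial_y\int uW\,dx .
\]
Together with \eqref{al2}, this shows that $|\F(t)-\F(0)|$ is at most
\[
\mathcal B(t,Y):=C\sum_\pm\int_{-|t|}^{|t|}\big(1+\|u(s,\cdot,\pm Y)\|\big)\|W(s,\cdot,\pm Y)\|_{H^1(\R)}\,ds .
\]
The integrand is bounded uniformly in $Y$ and $|s|\leq|t|$, since $w,W\in C(\R;H^\infty(\X))$. On the plane it tends to zero as $Y\to\infty$, so dominated convergence applies.
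\end{proof}

\subsection{Global bounds in $L^2$}

\noindent{\bf Proof of Theorem \ref{thm1}.} Put
\[
\delta(t,y)=\inf_\gamma\|u(t)-R_\gamma\|_{L^2(\R\times[y-1,y+1])},\qquad\eps=\|w_0\|_{L^2(\R^2)}.
\]
First let $w_0\in\partial_xH^\infty$. Proposition \ref{strip} gives
\[
\delta(t,y)^2\lesssim\int_{y-1}^{y+1}e(t,y')\,dy',\qquad|y|\leq Y-1.
\]
Recall that $e\geq0$. Using \eqref{keyest} and letting $Y\to\infty$, we find
\begin{equation}\label{deltabd}
\int_\R\delta(t,y)^2\,dy+\sup_y\delta(t,y)^2\lesssim\eps^2 .
\end{equation}
Similarly, \eqref{KyFan} and \eqref{keyest} give $\int\G(u(t,\cdot,y))\,dy\leq\eps^2$. By Lemma \ref{static}, this implies \eqref{amp}.

For general $w_0\in L^2$, approximate it by elements of $\partial_xH^\infty$. By Proposition \ref{WP}, the corresponding perturbations at time $t$ converge in $L^2(\R^2)$. Hence $\delta(t,y)$ converges for every $y$. Along a subsequence, $\beta_j(t,y)$ converges for almost every $y$. Fatou's lemma extends \eqref{deltabd} and \eqref{amp} to $w_0$. \hfill$\Box$

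\medskip
\noindent{\bf Proof of Theorem \ref{thm2}.} By \eqref{deltabd}, $\delta(t,y)\lesssim\eps_0$ everywhere. Fix $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta=1$, and let a bar denote convolution with $\zeta$ in $y$. The distance in $L^2(\R)$ from $\bar u(t,\cdot,y)$ to the set of multisolitons $R_\gamma$ is $O(\delta(t,y))$.

{\bf Step 1. Definition of $\Gamma$.} Write $\partial_j=\partial_{\gamma_j}$ and $A_{ij}(\gamma)=\ip{\partial_iR_\gamma}{\partial_jR_\gamma}$. Letting $\gamma'\to\gamma$ in \eqref{bilip} shows that $A\sim1$ as a positive matrix.

Consider the function $\gamma\mapsto\frac12\|\bar u(t,\cdot,y)-R_\gamma\|^2$. By \eqref{bilip}, the set where it is at most a fixed large multiple of $\eps_0^2$ lies in a ball of radius $O(\eps_0)$. On this ball its Hessian is $A+O(\eps_0)$, by Lemma \ref{unif}. For small $\eps_0$ it thus has a unique minimizer $\Gamma(t,y)$, which depends continuously on $(t,y)$.

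Comparing with any $\gamma$ in the definition of $\delta$ and using the triangle inequality, we get
\begin{equation}\label{rsmall}
\|u(t)-R_{\Gamma(t,y)}\|_{L^2(\R\times[y-1,y+1])}\lesssim\delta(t,y).
\end{equation}

{\bf Step 2. Derivatives of $\Gamma$.} The minimizer solves $\Theta(t,y,\Gamma)=0$, where
\[
\Theta_j(t,y,\gamma)=\ip{\bar u(t,\cdot,y)-R_\gamma}{\partial_jR_\gamma}.
\]
By \eqref{ident}, $\partial_jR_\gamma=\varphi_j'$ with $\varphi_j=4\kappa_j\phi_j^2$. Testing \eqref{KP} against $\varphi_j(x)\zeta(y-y')$ gives
\begin{equation}\label{Thetat}
\partial_t\Theta_j=\ip{\bar u}{\varphi_j''''}-3\ip{\overline{u^2}}{\varphi_j''}+3\ip{\bar u_{yy}}{\varphi_j}.
\end{equation}
This identity holds for smooth solutions and, after integration in $t$, passes to limits in $C_tL^2$. Its right side is continuous. Thus $\Theta$ is $C^1$, and the implicit function theorem shows that $\Gamma$ is $C^1$.

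Fix $(t,y)$ and write $u=R+r$ with $R=R_{\Gamma(t,y)}$. By \eqref{rsmall} and Lemma \ref{unif}, at $\gamma=\Gamma(t,y)$ we have
\[
\partial_\gamma\Theta=-A+O(\delta),\qquad\partial_y\Theta=O(\delta).
\]
The terms of \eqref{Thetat} that contain $r$ are $O(\delta+\delta^2)=O(\delta)$. The remaining terms equal
\[
\ip{-R'''+6RR'}{\partial_jR}=(A\mathbf c)_j,
\]
because $R_{\gamma+t\mathbf c}$ solves KdV. Hence
\[
|\partial_y\Gamma(t,y)|+|\partial_t\Gamma(t,y)-\mathbf c|\lesssim\delta(t,y).
\]
By \eqref{deltabd}, this bounds the last two terms in \eqref{mod1}.

{\bf Step 3. Conclusion.} For $|y-y'|\leq1$, \eqref{bilip} gives
\[
\|R_{\Gamma(t,y')}-R_{\Gamma(t,y)}\|^2\lesssim\int_{y-1}^{y+1}|\partial_y\Gamma|^2.
\]
Combine this with \eqref{rsmall} and integrate in $y$. This bounds the first term in \eqref{mod1}.

At $t=0$, minimality and \eqref{bilip} give $|\Gamma(0,y)-\gamma^0|\lesssim\|\bar w_0(\cdot,y)\|$. Integrating the bound on $\partial_t\Gamma$ yields
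\[
\|\Gamma(t)-\gamma^0-t\mathbf c\|_{L^2_y}\lesssim\eps(1+|t|).
\]
Now \eqref{mod2} follows from $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^2}\|g'\|_{L^2}$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm3}.} By Proposition \ref{WP} and density, we may assume $w_0\in\partial_xH^\infty(\R\times\T_L)$. Fix $t$ and take $Y=KL/2$ with $K\in\mathbb N$. By Proposition \ref{key}, one of the $K$ periods $I$ that make up $[-Y,Y]$ satisfies
\[
\int_Ie(t,y)\,dy\leq\|w_0\|_{L^2(\R\times\T_L)}^2+\frac{\mathcal B(t,Y)}K .
\]
Apply Proposition \ref{strip} on $I$, use the periodicity of $u$, and let $K\to\infty$. \hfill$\Box$

\end{document}
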